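\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Rey}{\mathsf{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Stability of plane flow past an obstacle]
{Long-time stability of two-dimensional viscous flow past an obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a steady plane Navier--Stokes flow past an obstacle is
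nonlinearly asymptotically stable under small finite-energy
perturbations, at any Reynolds number, if the linearized equations have
no growing or neutral mode. This spectral condition is necessary and
sufficient for the linearized energy estimate. It holds at small
Reynolds number $\Rey$, where the Finn--Smith flow attracts an $L^2$
ball of radius $c|\log \Rey|$. The wake is a scale-critical perturbation
of arbitrary size. We control it by sup norm bounds across the wake,
adapting an idea introduced by Nguyen and Zumbrun for compressible
boundary layers.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let
\begin{equation}\label{profile}
u=U(x),\qquad \lim_{|x|\to\infty}U(x)=e_1=(1,0),
\end{equation}
be a steady solution of the incompressible Navier--Stokes equations
\begin{equation}\label{NS}
u_t+u\cdot\nabla u+\nabla p=\Delta u,\qquad \dv u=0,\qquad
x\in\Omega=\RR^2\setminus\cB,
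\end{equation}
with time-independent Dirichlet data on the boundary of the obstacle
$\cB$. The viscosity and the free-stream speed have been scaled to one,
so the Reynolds number is the size of $\cB$. In practice, stability of
such a flow is decided by computing eigenvalues of the linearized
equations. This procedure has been justified in bounded domains and in
three-dimensional exterior domains. Our purpose is to justify it in the
plane, which is the setting of the classical example, flow past a
cylinder.

\subsection{Equations and assumptions}
We write $w:=U-e_1$ and $B_R:=\{|x|<R\}$, and make two hypotheses.
\medskip

(H0) $\Omega$ is a connected open set with smooth nonempty boundary,
$\cB\subset B_R$ for some $R\ge1$, and $U$ is smooth on $\bar\Omega$.
\medskip

(H1) $w(x)=O(|x|^{-1/2})$ as $|x|\to\infty$.
\medskip

\noindent
Neither smallness nor symmetry is assumed. Hypothesis (H1) holds for
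every ``physically reasonable'' solution, meaning one with
$w=O(|x|^{-1/4-\delta})$ for some $\delta>0$ \cite{Sm}. Solutions of
\eqref{profile}--\eqref{NS} with finite Dirichlet integral are of this
type; see \cite{Sa2} and \cite[Chapter XII]{G1}.

\begin{example}\label{cyl}
The basic case is a disc with $U=0$ on $\partial\Omega$. Computations
indicate that the first instability occurs at Reynolds number between
$45$ and $47$, when a pair of eigenvalues crosses the imaginary axis
\cite{J}. Rotating cylinders, arrays of cylinders, and airfoils with
suction or blowing are also allowed.
\end{example}

\begin{example}\label{FSex}
Let $\cB=\Rey\,\cB_1$, where $\cB_1$ is a fixed smooth simply connected
body with the origin in its interior. Finn and Smith \cite{FS} (see
also \cite{KR}) proved that for small $\Rey>0$ there is a smooth
solution with $U=0$ on $\partial\Omega$ and
\begin{equation}\label{FSbound}
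|w(x)|\le \frac{C\,h(x)}{|\log\Rey|},\qquad
h(x):=\begin{cases}\log(2/|x|),&|x|\le1,\\ |x|^{-1/2},&|x|>1,\end{cases}
\end{equation}
where $C$ depends only on $\cB_1$.
\end{example}

Set $Tv:=w\otimes v+v\otimes w$. The perturbation $v=u-U$ satisfies
\begin{equation}\label{pert}
\begin{gathered}
v_t+\partial_1v-\Delta v+\nabla p+\dv(Tv+F)=0,\qquad \dv v=0,\\
v|_{\partial\Omega}=0,\qquad v(0)=v_0,
\end{gathered}
\end{equation}
with $F=v\otimes v$. By the \emph{linearized problem} we mean
\eqref{pert} with a prescribed tensor $F\in L^2_{t,x}$.

We denote by $\|\cdot\|$ and $(\cdot,\cdot)$ the norm and inner product
of $L^2$, and we write $\|wv\|$ for the norm of $|w||v|$. Let
$V:=\{v\in H^1_0(\Omega):\dv v=0\}$, and let $L^2_\sigma$ be its closure
in $L^2$. Elements of these spaces are always extended by zero to
$\RR^2$. A solution of \eqref{pert} is a function
$v\in C([0,\infty);L^2_\sigma)\cap L^2_{loc}([0,\infty);V)$ with
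$v(0)=v_0$ and
\[
\frac{d}{dt}(v,\varphi)+(\partial_1v,\varphi)+(\nabla v,\nabla\varphi)
=(Tv+F,\nabla\varphi)\qquad\text{for all }\varphi\in V.
\]
Since $w$ is bounded, the usual Galerkin construction
\cite[Chapter III]{T} gives a unique global solution of either problem
for every $v_0\in L^2_\sigma$, and this solution satisfies the energy
identity. The issue is its behavior as $t\to\infty$.

\subsection{Strong spectral stability}
The eigenvalue problem associated with \eqref{pert} is
\begin{equation}\label{eig}
\lambda v+U\cdot\nabla v+v\cdot\nabla U-\Delta v+\nabla p=0,\qquad
\dv v=0,\qquad v|_{\partial\Omega}=0.
\end{equation}

\begin{definition}
The flow $U$ is \emph{strongly spectrally stable} if the following
condition holds.
\medskip

(D) For $\Re\lambda\ge0$, $\lambda\ne0$, problem \eqref{eig} has no
nonzero solution in $H^1(\Omega)$. For $\lambda=0$, it has no nonzero
solution with $v\in L^4(\Omega)$ and $\nabla v\in L^2(\Omega)$.
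\end{definition}

The origin always belongs to the essential spectrum, so there is no
spectral gap. A steady mode carries a wake, which lies in $L^4$ but not
in $L^2$. The second part of (D) is thus the usual nondegeneracy of $U$
as a solution of the steady problem.

\subsection{Main results}

\begin{theorem}[Linearized stability]\label{theo-lin}
Assume (H0)--(H1). Then (D) holds if and only if there is a constant $C$
such that every solution of the linearized problem satisfies
\begin{equation}\label{linest}
\sup_{t\ge0}\|v(t)\|^2+\int_0^\infty\|\nabla v\|^2\,dt
\le C\Big(\|v_0\|^2+\int_0^\infty\|F\|^2\,dt\Big).
\end{equation}
In that case $\|v(t)\|\to0$ as $t\to\infty$.
\end{theorem}

\begin{theorem}[Nonlinear stability]\label{theo-nonlin}
Assume (H0)--(H1) and (D). There are $\eps_0,C>0$ such that, if
$v_0\in L^2_\sigma$ and $\|v_0\|\le\eps_0$, then the solution $u=U+v$ of
\eqref{NS} with initial value $U+v_0$ satisfies
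\begin{equation}\label{nl1}
\sup_{t\ge0}\|v(t)\|^2+\int_0^\infty\|\nabla v\|^2\,dt\le C\|v_0\|^2,
\qquad \lim_{t\to\infty}\|v(t)\|=0.
\end{equation}
Moreover, for $t\ge1$ and $2\le p<\infty$,
\begin{equation}\label{nl2}
\|\nabla v(t)\|\le Ct^{-\frac14}\|v_0\|,\qquad
\|v(t)\|_{L^p}\le C_p\,t^{-\frac14+\frac1{2p}}\|v_0\|.
\end{equation}
\end{theorem}

At small Reynolds number no spectral hypothesis is needed, and the
perturbation may be large.

\begin{cor}\label{smallRe}
For all sufficiently small $\Rey$, the Finn--Smith flow of Example
\ref{FSex} satisfies (D), and Theorem \ref{theo-nonlin} holds with
$\eps_0=c|\log\Rey|$, where $c>0$ depends only on $\cB_1$.
\end{cor}

\begin{remark}
The converse half of the linearization principle is standard. Suppose
that \eqref{eig} has an $H^1$ eigenfunction with $\Re\lambda>0$. Then
the linearized time-one map has spectral radius greater than one, and it
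differs from the nonlinear time-one map by $O(\|v_0\|^2)$. Hence $U$ is
nonlinearly unstable in $L^2$ by \cite[Theorem 5.1.5]{He}. Only flows
having a neutral mode are left undecided.
\end{remark}

\begin{remark}
The data need not be localized. The rates in \eqref{nl2} hold for all
admissible data, and we do not claim that they are optimal.
\end{remark}

\subsection{Discussion and open problems}

In bounded domains the linearization principle is due to Prodi, Yudovich
and Sattinger \cite{P,Y,Sat}. For flow past a three-dimensional body,
stability at small Reynolds number was proved by Heywood and Shibata
\cite{Hey,Sh}. Spectral criteria without smallness were obtained in
three dimensions by Sazonov, Deuring and Neustupa \cite{Sa1,DN,Ne}.

In the plane, even the Finn--Smith flow resisted analysis for fifty
years. Hishida \cite{Hi} proved decay estimates for the exterior Oseen
semigroup. Maekawa \cite{M} then showed that the Finn--Smith flow is
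asymptotically stable under small, well-localized perturbations. This is
the closest earlier work. Corollary \ref{smallRe} removes the
localization and admits energies that tend to infinity as $\Rey\to0$.
Beyond small Reynolds number, Galdi \cite{G2} proved a Hopf bifurcation
theorem under spectral hypotheses, but we know of no earlier stability
theorem.

The difficulty is the wake. Far downstream,
\[
w\approx\beta\,(4\pi x_1)^{-1/2}e^{-x_2^2/4x_1}\,e_1,
\]
where $-\beta$ is, for a fixed impermeable body, the drag. Amplitude
times width is independent of $x_1$. So the local Reynolds number of a
plane wake does not decay, as it does in three dimensions. In the norms
attached to the energy estimate, $T$ is therefore not compact, and it is
not small unless $\beta$ is.

Our starting point is the treatment by Nguyen and Zumbrun \cite{NZ} of
large-amplitude compressible boundary layers. There, certain terms
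concentrated in the layer decay too slowly to be handled in $L^2$. Those
authors close the argument, without pointwise bounds on the time-dependent
Green function, by carrying along a norm that is $L^2$ along the layer
and $L^\infty$ across it, in which the solution is better behaved. We
apply this idea with the wake in place of the layer. A first bound on
the supremum across the wake shows that $T$ is bounded (Lemma
\ref{mixed}). The energy production in the wake requires the cross-stream
velocity $v_2$, up to a compact term, and $v_2$ obeys a better sup norm
bound (Lemma \ref{improved}). At temporal frequency $\tau$, this confines
the loss of compactness to the region $x_1\sim\tau^{-2}$.

That region has no counterpart in \cite{NZ}. After rescaling, the
equations there become an evolution problem in $x_1$, which has no
nontrivial solution starting from zero, whatever the size of $\beta$
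(Lemma \ref{farwake}). This limit problem is a version of the
parabolized stability equations used in computations \cite{BHS}.

We also borrow several classical devices. The passage from weighted
resolvent bounds to space-time bounds follows Kato \cite{Ka}. The proof
of the resolvent bounds by contradiction follows the limiting absorption
principle of Agmon \cite{Ag}. The test function in Lemma \ref{transport}
is a variant of the Hilbert transform multiplier of Kaplan \cite{Kap}.
The better behavior of the cross-stream component is familiar from the
steady theory \cite{FS,G1}.

Several questions are left open. Outside the small Reynolds number range
we take both $U$ and (D) as given, and it would be valuable to verify
them for Example \ref{cyl} by rigorous computation. We do not know
whether Corollary \ref{smallRe} holds with $\eps_0=\infty$. Finally, we
do not treat a body started from rest, since the perturbation then has
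infinite energy.

\section{The wake: decomposition and mixed-norm bounds}

\subsection{Decomposition}
Set
\[
\Gamma(x):=(4\pi x_1)^{-1/2}e^{-x_2^2/4x_1}\quad\text{for }x_1>0,
\qquad \Gamma(x):=0\quad\text{for }x_1\le0.
\]
Fix a smooth function $\vartheta(x_1)$ with values in $[0,1]$, equal to
$0$ for $x_1\le1$ and to $1$ for $x_1\ge2$. Let $\PP$ be the Leray
projection on $\RR^2$. Its symbol is $\xi^\perp\otimes\xi^\perp/|\xi|^2$,
where $\xi^\perp=(-\xi_2,\xi_1)$.

We recall two facts about the Oseen system
\cite[Sections VII.3 and VII.4]{G1}. First, the kernel $E$ of
$(\partial_1-\Delta)^{-1}\PP$ is locally integrable, and
\begin{equation}\label{Oseen}
E(x)=\Gamma(x)\,e_1\otimes e_1+O(|x|^{-1}),\qquad
\nabla E(x)=O(|x|^{-1})\qquad\text{as }|x|\to\infty.
\end{equation}
Second, by Lizorkin's theorem, a Fourier multiplier $m$ is bounded from
$L^q(\RR^2)$ to $L^p(\RR^2)$, $1<q\le p<\infty$, if
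\[
|\xi_1\xi_2|^{\frac1q-\frac1p}\,
|(\xi_1\partial_{\xi_1})^{j}(\xi_2\partial_{\xi_2})^{k}m|\le C
\qquad\text{for }j,k\in\{0,1\}.
\]
Put $d_\gamma=\gamma+i\xi_1+|\xi|^2$. The theorem applies, uniformly in
$\gamma\ge0$, to
\begin{equation}\label{mult}
\frac{\xi_1}{d_\gamma},\quad \frac{\xi}{d_\gamma},\quad
\frac1{d_\gamma},\qquad\text{with}\quad
\frac1q-\frac1p=0,\quad\frac13,\quad\frac23,\quad\text{respectively.}
\end{equation}

Define $\cM_\gamma G:=-(\gamma+\partial_1-\Delta)^{-1}\PP\dv G$. Its
symbol contains a factor $\xi_1$ in the second component, and also in
the terms acting on $G_{11}$. Write $G'$ for the entries of $G$ other
than $G_{11}$. From \eqref{mult} and the boundedness of the Riesz
transforms we obtain, for $1<q<\infty$ and $3/2<p<\infty$,
\begin{equation}\label{Mbounds}
\|(\cM_0G)_2\|_{L^q}\le C\|G\|_{L^q},\qquad
\|\cM_0G\|_{L^p}\le C\big(\|G_{11}\|_{L^p}
+\|G'\|_{L^{3p/(3+p)}}\big).
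\end{equation}

Let $\chi$ be a smooth cutoff with $\chi=0$ on $B_{2R}$ and $\chi=1$
outside $B_{3R}$, and let $S:=\{2R\le|x|\le3R\}$.

\begin{lemma}\label{rep}
Suppose that $z\in L^6$ and $G\in L^{9/4}$ are smooth on $\{|x|>R\}$ and
satisfy there $\partial_1z-\Delta z+\nabla q+\dv G=0$, $\dv z=0$. Then
\[
z=\beta\vartheta\Gamma e_1+z^0+\cM_0(\chi G)\qquad\text{for }|x|\ge3R,
\]
where $\beta$ is a constant and
$|\beta|+\sup|x||z^0(x)|\le C_R(\|z\|_{C^2(S)}+\|G\|_{C^1(S)})$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the multiple of $x/|x|^2$ that has the same flux as $z$
through large circles. Then $z-\sigma=\nabla^\perp\psi$ for a
single-valued $\psi$. Since $\sigma$ is a harmonic gradient, $z-\sigma$
satisfies the same equation as $z$, with pressure $q'=q+\sigma_1$.
Normalize $\psi$ and $q'$ to have mean zero on $S$. The field
$\tilde z=\nabla^\perp(\chi\psi)$ satisfies
\[
\partial_1\tilde z-\Delta\tilde z+\nabla(\chi q')+\dv(\chi G)=f
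\qquad\text{on }\RR^2,
\]
where $f$ is supported in $S$ and
$\|f\|_{L^\infty}\le C_R(\|z\|_{C^2(S)}+\|G\|_{C^1(S)})$.

The difference $\tilde z-E*f-\cM_0(\chi G)$ is divergence free, and its
curl is annihilated by $\partial_1-\Delta$. Its Fourier transform is
therefore supported at the origin, so it is a polynomial. It lies in
$L^6+L^4+L^9$, and hence vanishes. The claim follows from \eqref{Oseen},
with $\beta=\int f_1$ and $z^0=\sigma+E*f-\beta\vartheta\Gamma e_1$.
\end{proof}

\begin{proposition}\label{decomp}
Under (H0)--(H1), there is $\beta\in\RR$ such that
\begin{equation}\label{wdec}
w=We_1+w^r,\qquad W:=\beta\vartheta\Gamma,\qquad w^r\in L^3(\Omega).
\end{equation}
Also $w\in L^q$ for all $q>3$, and $w_2\in L^q$ for all $q>2$. In
Example \ref{FSex}, with $R=1$ and $\Rey$ small,
\begin{equation}\label{smallwake}
|\beta|+\|w^r\|_{L^3}\le C/|\log\Rey|.
\end{equation}
\end{proposition}

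\begin{proof}
Apply Lemma \ref{rep} with $z=w$ and $G=w\otimes w$. By (H1), $w\in L^q$
for $q>4$, so $G\in L^q$ for $q>2$. The first bound in \eqref{Mbounds}
gives $w_2\in L^q$ for $q>2$. Hence $G_{11}\in L^3$ and
\[
\|G'\|_{L^{3/2}}\le C\|w\|_{L^{9/2}}\|w_2\|_{L^{9/4}}<\infty .
\]
The second bound in \eqref{Mbounds}, with $p=3$, gives \eqref{wdec}.
Since $W\in L^q$ for $q>3$ and $w^r$ is bounded, $w\in L^q$ for $q>3$.

In Example \ref{FSex}, \eqref{FSbound} and interior estimates for the
Stokes system bound $\|w\|_{C^2(S)}$ by $C/|\log\Rey|$. The same bound
holds for $\|w\|_{L^q(\Omega)}$, $4<q<\infty$, and for
$\|w\|_{L^q(\Omega\cap B_3)}$, $q<\infty$. The preceding estimates then
give \eqref{smallwake}.
\end{proof}

\begin{cor}\label{zeromode}
If $v\in L^6(\Omega)$, $\nabla v\in L^2(\Omega)$, and $v$ solves
\eqref{eig} with $\lambda=0$, then $v\in L^4(\Omega)$.
\end{cor}

\begin{proof}
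By elliptic regularity $v$ is smooth. Apply Lemma \ref{rep} with $z=v$
and $G=Tv$. By Proposition \ref{decomp}, $G\in L^q$ for $2<q\le6$, so
$v_2\in L^3$ by \eqref{Mbounds}. Since $w\in L^4$ and $w_2\in L^{12/5}$,
the bound $|G'|\le C(|w||v_2|+|w_2||v|)$ gives $G'\in L^{12/7}$. Now use
\eqref{Mbounds} with $p=4$.
\end{proof}

\subsection{Sup norm bounds across the wake}
For $\Re\lambda\ge0$ and $v\in H^1(\RR^2)$ define
\begin{equation}\label{Ndef}
N_\lambda(v)^2:=\int_{\RR^2}\big(|\lambda+i\xi_1|+|\xi|^2\big)
|\hat v(\xi)|^2\,d\xi,
\end{equation}
with the unitary Fourier transform. Note that
$\|\nabla v\|\le N_\lambda(v)$.

In this subsection $N=N_\lambda(v)$, $\tau=\Im\lambda$, and
$\mu=|\tau+\xi_1|$. We let $\tilde v(\xi_1,x_2)$ be the Fourier
transform in $x_1$ alone, and put
$a(\xi_1)=\|\tilde v(\xi_1,\cdot)\|_{L^2(\RR)}$. Thus
\begin{equation}\label{abound}
\int(\mu+\xi_1^2)\,a^2\,d\xi_1\le N^2 .
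\end{equation}
We use the one-dimensional inequality $\sup|g|^2\le\|g\|\|g'\|$, and the
Sobolev and Hardy inequalities
\begin{equation}\label{1d}
\|g\|_{L^{2/(1-2\theta)}(\RR)}+\||x_1|^{-\theta}g\|_{L^2(\RR)}
\le C_\theta\|g\|_{\dot H^\theta(\RR)},\qquad 0<\theta<\tfrac12 .
\end{equation}
All constants are independent of $\lambda$.

\begin{lemma}\label{mixed}
For $v\in H^1(\RR^2)$,
\begin{gather}
\int\mu^{1/2}\sup_{x_2}|\tilde v(\xi_1,x_2)|^2\,d\xi_1
\le N\|\nabla v\|,\label{m1}\\
\|v\|_{H^1(B_{2R})}^2\le C_RN\|\nabla v\|,\qquad
\|v\|_{L^6}+\|\Gamma v\|\le CN.\label{m2}
\end{gather}
Consequently, with $K:=C(|\beta|+\|w^r\|_{L^3})$,
\begin{equation}\label{K}
\|wv\|\le KN_\lambda(v)\qquad\text{for all }v\in V.
\end{equation}
\end{lemma}

\begin{proof}
We have $\sup_{x_2}|\tilde v|^2\le
a(\xi_1)\|\partial_2\tilde v(\xi_1,\cdot)\|$, so \eqref{m1} follows from
\eqref{abound} and the Cauchy--Schwarz inequality. For
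$g_{x_2}:=e^{i\tau x_1}v(\cdot,x_2)$ this gives
\[
\sup_{x_2}\|g_{x_2}\|^2_{\dot H^{1/4}}\le N\|\nabla v\|,\qquad
\int\|g_{x_2}\|^2_{\dot H^{1/2}}\,dx_2\le N^2 .
\]
The local bound in \eqref{m2} follows from $\dot H^{1/4}\subset L^4$.
The $L^6$ bound follows by integrating
\[
\|g_{x_2}\|_{L^6}^6\le C\|g_{x_2}\|_{\dot H^{1/3}}^6
\le C\|g_{x_2}\|_{\dot H^{1/4}}^4\|g_{x_2}\|_{\dot H^{1/2}}^2 .
\]
Next, $|v(x)|^2\le2|v(x_1,0)|^2+2|x_2|\,\|\partial_2v(x_1,\cdot)\|^2$.
For $x_1>0$ we have $\int\Gamma^2dx_2=(8\pi x_1)^{-1/2}$ and
$\int|x_2|\Gamma^2dx_2\le C$. Hence, by \eqref{1d},
\[
\|\Gamma v\|^2\le C\||x_1|^{-1/4}g_0\|_{L^2(\RR)}^2
+C\|\partial_2v\|^2\le CN^2 .
\]
Finally, \eqref{K} follows from \eqref{wdec}, \eqref{m2} and H\"older's
inequality.
\end{proof}

For the cross-stream component, incompressibility gives more.

\begin{lemma}\label{improved}
If $v\in H^1(\RR^2)$ and $\dv v=0$, then for every $X\ge1$,
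\begin{equation}\label{imp}
\int_{X\le x_1\le2X}|\Gamma v_2|^2\,dx\le
C\Big(X^{-1/2}+\min\big\{(\tau^2X)^{1/4},(\tau^2X)^{-1/4}\big\}\Big)N^2 .
\end{equation}
The minimum is understood to be zero when $\tau=0$.
\end{lemma}

\begin{proof}
Since $\partial_2\tilde v_2=-i\xi_1\tilde v_1$,
\begin{equation}\label{supv2}
\sup_{x_2}|\tilde v_2(\xi_1,x_2)|^2\le|\xi_1|\,a(\xi_1)^2 .
\end{equation}
Write $v_2=v'+v''$, where $v'$ contains the frequencies with
$\mu\ge|\tau|/2$ and $v''$ the others. If $\mu\ge|\tau|/2$, then
$|\xi_1|\le3\mu$. So \eqref{supv2} and \eqref{abound} give
\[
\sup_{x_2}\|v'(\cdot,x_2)\|_{L^2(\RR)}^2\le3N^2 .
\]
If $\mu<|\tau|/2$, then $|\tau|/2\le|\xi_1|\le2|\tau|$, and for
$0<\theta<1/2$,
\[
\mu^{2\theta}|\xi_1|\le|\xi_1|^{4\theta-1}(\mu+\xi_1^2)
\le 2|\tau|^{4\theta-1}(\mu+\xi_1^2).
\]
Thus $\|e^{i\tau x_1}v''(\cdot,x_2)\|_{\dot H^\theta}^2
\le2|\tau|^{4\theta-1}N^2$, and Hardy's inequality yields
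\[
\sup_{x_2}\int_X^{2X}|v''|^2\,dx_1
\le C_\theta X^{2\theta}|\tau|^{4\theta-1}N^2
=C_\theta X^{1/2}(\tau^2X)^{2\theta-1/2}N^2 .
\]
Take $\theta=3/8$ and $\theta=1/8$, and use
$\int\sup_{X\le x_1\le2X}\Gamma^2\,dx_2\le CX^{-1/2}$.
\end{proof}

\section{Linearized estimates}

\subsection{Resolvent bounds}
We study solutions $v\in V$, now complex valued, of
\begin{equation}\label{res}
((\lambda+\partial_1)v,\varphi)+(\nabla v,\nabla\varphi)
=(Tv+F,\nabla\varphi)\qquad\text{for all }\varphi\in V.
\end{equation}
The aim is the uniform bound
\begin{equation}\label{R}
N_\lambda(v)\le C_*\|F\|\qquad\text{for all }\Re\lambda>0 .
\end{equation}

To use test functions that do not vanish on the obstacle, we correct
them as follows. Fix $\chi_0\in C_c^\infty(B_{2R})$ equal to $1$ on
$B_R$. For a divergence-free $\varphi\in H^1(\RR^2)$, let $\psi$ be its
stream function with mean zero on $B_{2R}$, and set
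$\cC\varphi:=\nabla^\perp(\chi_0\psi)$. Then
\begin{equation}\label{corr}
\varphi-\cC\varphi\in V,\qquad
\|\cC\varphi\|_{H^j}\le C_R\|\varphi\|_{H^j(B_{2R})},\quad j=0,1 .
\end{equation}

\begin{lemma}\label{transport}
Let $\Re\lambda\ge0$, $v\in V$ and $G,g\in L^2$. Suppose that
\[
((\lambda+\partial_1)v,\varphi)=(G,\nabla\varphi)+(g,\varphi)
\qquad\text{for all }\varphi\in V .
\]
Then $N=N_\lambda(v)$ and $D=\|\nabla v\|$ satisfy
\begin{align}
N^2&\le C\big(\|G\|(ND)^{1/2}+ND+\|g\|\|v\|\big),\label{t1}\\
N^2&\le C\big(D^2+\|G\|^2+\|g\|\|v\|\big),\label{t2}
\end{align}
where $C$ depends only on $R$.
\end{lemma}

\begin{proof}
Estimate \eqref{t2} follows from \eqref{t1} by Young's inequality.

If $|\lambda|\ge1$, take $\varphi=v$. This gives
$|\lambda|\|v\|^2\le D\|v\|+\|G\|D+\|g\|\|v\|$. We also have
$2D\|v\|\le D^2+|\lambda|\|v\|^2$ and
$N^2\le|\lambda|\|v\|^2+D\|v\|+D^2$. Therefore
$N^2\le C(D^2+\|G\|D+\|g\|\|v\|)$, which implies \eqref{t1} since
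$D\le N$.

If $|\lambda|\le1$, define $\varphi_0$ by
\[
\hat\varphi_0=\frac{\lambda+i\xi_1}{|\lambda+i\xi_1|}\,\hat v .
\]
It is divergence free, and $|\hat\varphi_0|=|\hat v|$. By \eqref{m2} and
\eqref{corr}, $b=\cC\varphi_0$ satisfies $\|b\|_{H^1}\le C(ND)^{1/2}$
and $\|b\|\le C\|v\|$. Testing with $\varphi_0-b$, we get
\[
N^2-D^2=((\lambda+\partial_1)v,\varphi_0)
=(G,\nabla(\varphi_0-b))+(g,\varphi_0-b)+((\lambda+\partial_1)v,b).
\]
The last term is at most $C\|v\|_{H^1(B_{2R})}\|b\|\le CND$, and
\eqref{t1} follows.
\end{proof}

For a solution of \eqref{res}, apply \eqref{t1} with $G=Tv+F-\nabla v$
and $g=0$. If $N\ge\|F\|$, then $\|G\|\le(2K+2)N$ by \eqref{K}, so
$N^2\le CN^{3/2}D^{1/2}$. In all cases, therefore,
\begin{equation}\label{NbyD}
N_\lambda(v)\le C_0\big(\|\nabla v\|+\|F\|\big),
\end{equation}
where $C_0$ depends only on $R$ and on an upper bound for $K$. No
smallness of $K$ is needed here. Taking $\varphi=v$ in \eqref{res} gives
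also
\begin{equation}\label{energy}
\|\nabla v\|^2\le\Re(Tv+F,\nabla v),\qquad\text{hence}\qquad
\|\nabla v\|\le2\|wv\|+\|F\| .
\end{equation}

\begin{proposition}[Small Reynolds number]\label{res-small}
In Example \ref{FSex}, for $\Rey$ small, $K\le C/|\log\Rey|$, and
\eqref{R} holds with $C_*$ independent of $\Rey$.
\end{proposition}

\begin{proof}
Take $R=1$. The bound on $K$ is \eqref{smallwake}. By \eqref{NbyD},
\eqref{energy} and \eqref{K},
$N_\lambda(v)\le2C_0KN_\lambda(v)+2C_0\|F\|$, and the first term on the
right can be absorbed.
\end{proof}

In the general case we argue by contradiction. Call a sequence of
solutions $(\lambda_n,v_n,F_n)$ of \eqref{res} \emph{singular} if
\[
\Re\lambda_n>0,\qquad N_{\lambda_n}(v_n)=1,\qquad \|F_n\|\to0 .
\]
By \eqref{NbyD}, every singular sequence satisfies
\begin{equation}\label{liminf}
\liminf_{n\to\infty}\|\nabla v_n\|>0 .
\end{equation}
We pass to subsequences without relabeling.

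\begin{proposition}[High- and mid-frequency bounds]\label{res-high}
Assume (H0)--(H1) and (D). For each $r>0$, \eqref{R} holds on
$|\lambda|\ge r$ with a constant depending on $r$.
\end{proposition}

\begin{proof}
Otherwise there is a singular sequence with $|\lambda_n|\ge r$. If
$|\lambda_n|\to\infty$, the weight in \eqref{Ndef} tends to infinity
uniformly, so $\|v_n\|\to0$. If $\lambda_n\to\lambda\ne0$, the weight is
bounded below, so $v_n$ is bounded in $V$. Its weak limit solves
\eqref{eig} and vanishes by (D). In both cases $v_n$ is bounded in $L^2$
and tends to zero in $L^2_{loc}$. Since $w$ vanishes at infinity,
$\|wv_n\|\to0$. Now \eqref{energy} contradicts \eqref{liminf}.
\end{proof}

At low frequencies we need a uniqueness result for the rescaled far
wake. In the variables $(s,y)\in\RR^2$, put
\[
\nabla':=(i,\partial_y),\qquad
T_0Z:=\beta\Gamma(s,y)\,(e_1\otimes Z+Z\otimes e_1).
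\]

\begin{lemma}\label{farwake}
Let $\beta\in\RR$ and $\kappa\ge0$. Suppose that $Z$, $\partial_yZ$ and
$T_0Z$ lie in $L^2(\RR^2)$, that $iZ_1+\partial_yZ_2=0$, and that
\begin{equation}\label{limit}
(Z,(\kappa-\partial_s)\Phi)+(\nabla'Z-T_0Z,\nabla'\Phi)=0
\end{equation}
for all $\Phi=(-\partial_y\zeta,i\zeta)$ with
$\zeta\in C_c^\infty(\RR^2)$. Then $Z=0$.
\end{lemma}

\begin{proof}
Let $\mathcal H=\{\Phi\in H^1(\RR_y):i\Phi_1+\Phi_2'=0\}$. Its elements
are exactly the fields $(-\zeta',i\zeta)$ with $\zeta\in H^2(\RR)$. So
$Z\in L^2(\RR;\mathcal H)$, and \eqref{limit} shows that
$\partial_sZ\in L^2(\RR;\mathcal H')$. By the Lions--Magenes lemma
\cite[Chapter III, Lemma 1.2]{T}, the function
$e(s):=\|Z(s)\|^2_{L^2_y}$ is locally absolutely continuous, and
\[
\tfrac12e'+(\kappa+1)e+\|\partial_yZ\|_{L^2_y}^2
=\Re\int\beta\Gamma\big(-2i|Z_1|^2-i|Z_2|^2
+Z_2\,\partial_y\bar Z_1\big)\,dy .
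\]
Only the last term contributes to the real part. As in \eqref{supv2},
$\sup_y|Z_2|^2\le\|Z_2\|_{L^2_y}\|Z_1\|_{L^2_y}\le e$. Since
$\int\Gamma^2dy\le s^{-1/2}$ for $s>0$, Young's inequality gives
\begin{equation}\label{gronwall}
e'+2e\le0\quad(s<0),\qquad
e'+2e\le\beta^2s^{-1/2}e\quad(s>0).
\end{equation}
On $(-\infty,0]$ the function $e$ is nonnegative, nonincreasing and
integrable, so it vanishes. As $s^{-1/2}$ is integrable at $0$,
Gronwall's inequality gives $e\equiv0$.
\end{proof}

\begin{proposition}[Low-frequency bounds]\label{res-low}
Assume (H0)--(H1) and (D). There is $r>0$ such that \eqref{R} holds on
$|\lambda|\le r$.
\end{proposition}

\begin{proof}
Otherwise there is a singular sequence with
$\lambda_n=\gamma_n+i\tau_n\to0$.

\medskip
\emph{Step 1: the near field.}
By \eqref{m2}, $v_n$ is bounded in $L^6$, and $\nabla v_n$ is bounded in
$L^2$. So $v_n$ converges in $L^2_{loc}(\RR^2)$ to a solution $v\in L^6$
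of \eqref{eig} with $\lambda=0$ and $\nabla v\in L^2$. By Corollary
\ref{zeromode} and (D), $v=0$. It follows that
\begin{equation}\label{compact}
\|fv_n\|\to0\qquad\text{for every fixed }f\in L^3,
\end{equation}
since $f$ can be approximated in $L^3$ by bounded functions of compact
support.

\medskip
\emph{Step 2: reduction to the cross-stream velocity.}
Write $T=T_W+T_r$ according to \eqref{wdec}. For $v\in V$,
\[
\Re(T_Wv,\nabla v)=-\int\partial_1W\,|v_1|^2
+\Re\int Wv_2\,(\partial_1\bar v_2+\partial_2\bar v_1).
\]
Hence \eqref{energy} and $\|\nabla v_n\|\le1$ give
\[
\|\nabla v_n\|^2\le\big\||\partial_1W|^{1/2}v_n\big\|^2
+C\big(\|w^rv_n\|+\|F_n\|+\|Wv_{n,2}\|\big).
\]
Here $\partial_1W$ is supported in $x_1\ge1$ and is bounded by
$Cx_1^{-3/2}e^{-x_2^2/8x_1}$, so $|\partial_1W|^{1/2}\in L^3$. In view
of \eqref{compact}, we contradict \eqref{liminf} once we show that
\begin{equation}\label{goal}
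\|Wv_{n,2}\|\to0 .
\end{equation}

\medskip
\emph{Step 3: localization along the wake.}
Let $\delta=2^{-j}$, $j\ge1$. Sum \eqref{imp} over the dyadic numbers
$X\ge1/\delta$ for which $\tau_n^2X\notin[\delta,1/\delta]$. This gives
\[
\|Wv_{n,2}\|^2\le C\delta^{1/4}+\int_{x_1\le1/\delta}|Wv_n|^2+I_n(\delta),
\qquad
I_n(\delta):=\int_{\delta\le\tau_n^2x_1\le2/\delta}|Wv_n|^2 .
\]
The restriction of $W$ to $x_1\le1/\delta$ lies in $L^3$, so the middle
term tends to zero by \eqref{compact}. It remains to find a subsequence
along which $I_n(\delta)\to0$ for every $\delta$. This is trivial if
$\tau_n=0$ infinitely often. Otherwise, after complex conjugation if
necessary, we may suppose that $k_n:=-\tau_n\in(0,1]$.

\medskip
\emph{Step 4: rescaling.}
Define $Z_n$ and $\kappa_n$ by
\[
v_n(x)=k_n^{1/2}e^{ik_nx_1}Z_n(s,y),\qquad
(s,y)=(k_n^2x_1,k_nx_2),\qquad \kappa_n=\gamma_n/k_n^2 .
\]
Under this substitution $\lambda_n+\partial_1$ becomes
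$k_n^2(\kappa_n+\partial_s)$, and $\nabla$ becomes $k_n\nabla'_n$, where
$\nabla_n':=(i+k_n\partial_s,\partial_y)$. Also
$\Gamma(x)=k_n\Gamma(s,y)$ and $dx=k_n^{-3}\,ds\,dy$. Therefore
\begin{align*}
1=N_{\lambda_n}(v_n)^2
&=\int\big(|\kappa_n+i\sigma|+(1+k_n\sigma)^2+\eta^2\big)
|\hat Z_n|^2\,d\sigma\,d\eta\\
&\ge c\int(1+\kappa_n+|\sigma|+\eta^2)|\hat Z_n|^2\,d\sigma\,d\eta,
\end{align*}
and
\[
I_n(\delta)\le\beta^2\int_{\delta\le s\le2/\delta}|\Gamma Z_n|^2\,ds\,dy .
\]
On this strip $\Gamma$ is bounded and tends to zero as $|y|\to\infty$.
Since $Z_n$ is bounded in $L^2$, it suffices to prove that $Z_n\to0$ in
$L^2_{loc}$.

This is clear if $\kappa_n\to\infty$. Otherwise let
$\kappa_n\to\kappa\ge0$. As $Z_n$ is bounded in $H^{1/2}(\RR^2)$, we may
assume that $Z_n\to Z$ in $L^2_{loc}$ and almost everywhere. The
sequences $\nabla_n'Z_n$ and $\vartheta(s/k_n^2)T_0Z_n$ are bounded in
$L^2$, because their norms equal $\|\nabla v_n\|$ and $\|T_Wv_n\|$. They
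therefore converge weakly to $\nabla'Z$ and $T_0Z$. In particular
$Z,\partial_yZ,T_0Z\in L^2$ and $iZ_1+\partial_yZ_2=0$.

\medskip
\emph{Step 5: the limit equation.}
Given $\zeta\in C_c^\infty(\RR^2)$, whose support may contain the
origin, set
\[
\Phi_n=\big(-\partial_y\zeta,(i+k_n\partial_s)\zeta\big),\qquad
\varphi_n(x)=k_n^{1/2}e^{ik_nx_1}\Phi_n(k_n^2x_1,k_nx_2).
\]
Then $\dv\varphi_n=0$, $\|\nabla\varphi_n\|\le C$, and
$|\varphi_n|+|\nabla\varphi_n|\le Ck_n^{1/2}$ pointwise. By \eqref{corr},
$\|\cC\varphi_n\|_{H^1}\to0$.

Test \eqref{res} with $\varphi_n-\cC\varphi_n$. The terms containing
$\cC\varphi_n$ tend to zero, since $\|v_n\|_{H^1(B_{2R})}$ and
$\|Tv_n\|$ are bounded. The term $(T_rv_n+F_n,\nabla\varphi_n)$ tends to
zero by \eqref{compact}. In the new variables, what remains is
\[
(Z_n,(\kappa_n-\partial_s)\Phi_n)
+\big(\nabla_n'Z_n-\vartheta(s/k_n^2)T_0Z_n,\nabla_n'\Phi_n\big)\to0 .
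\]
Thus $Z$ satisfies \eqref{limit}, and $Z=0$ by Lemma \ref{farwake}. This
proves \eqref{goal} and gives the desired contradiction.
\end{proof}

\subsection{Estimates on the solution operator}
The form $(\partial_1v,\varphi)+(\nabla v-Tv,\nabla\varphi)$ is bounded
on $V$, and it is coercive up to a multiple of $\|v\|^2$. Let $-L$ be
the associated operator, so that $L$ generates an analytic semigroup on
$L^2_\sigma$. Let $A$ be the Oseen operator, obtained in the same way
with $T=0$. Its adjoint $A^*$ corresponds to reversing the sign of
$\partial_1$. Both $z=e^{tA}z_0$ and $z=e^{tA^*}z_0$ satisfy
\begin{equation}\label{Oenergy}
\|z(t)\|^2+2\int_0^t\|\nabla z\|^2=\|z_0\|^2 .
\end{equation}

\begin{lemma}\label{Osmooth}
For $v_0\in L^2_\sigma$, we have
$\|w\,e^{tA}v_0\|_{L^2_{t,x}}\le C_RK\|v_0\|$.
\end{lemma}

\begin{proof}
For $\delta>0$ let $z(t)=e^{-\delta t}e^{tA}v_0$ if $t\ge0$, and
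$z(t)=e^{-\delta|t|}e^{|t|A^*}v_0$ if $t\le0$. Then $z$ is continuous at
$t=0$, it belongs to $L^2(\RR;V)$, and for $\varphi\in V$,
\[
\frac d{dt}(z,\varphi)+(\partial_1z,\varphi)
=-\operatorname{sgn}(t)\big[(\nabla z,\nabla\varphi)
+\delta(z,\varphi)\big]\qquad\text{on }\RR .
\]
Take the Fourier transform in $t$, apply \eqref{t2} and \eqref{K} with
$\lambda=i\tau$, and integrate in $\tau$. Plancherel's theorem, the
Cauchy--Schwarz inequality and \eqref{Oenergy} give
\[
\int_\RR\|wz\|^2\,dt\le C_RK^2\int_\RR
\big(\|\nabla z\|^2+\delta\|z\|^2\big)\,dt\le C_RK^2\|v_0\|^2 .
\]
Let $\delta\to0$.
\end{proof}

\begin{proposition}\label{smoothing}
If \eqref{R} holds, then every solution of the linearized problem
satisfies
\begin{equation}\label{wake-est}
\|wv\|_{L^2_{t,x}}\le C_1K\big(\|v_0\|+\|F\|_{L^2_{t,x}}\big),
\end{equation}
where $C_1$ depends only on $R$, $C_*$ and an upper bound for $K$.
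\end{proposition}

\begin{proof}
For $\Re\lambda>0$, the map $\lambda-A:V\to V'$ is invertible by the
Lax--Milgram lemma. The map $T:V\to L^2$ is compact, since $w$ vanishes
at infinity. So $\lambda-L:V\to V'$ is Fredholm of index zero, and it is
injective by \eqref{R}. Thus $L$ has no spectrum in $\Re\lambda>0$.
Since the semigroup is analytic, $\|e^{tL}\|\le C_\gamma e^{\gamma t}$
for every $\gamma>0$.

Suppose first that $v_0=0$. By causality we may assume that $F$ has
compact support in time. The semigroup bound and the energy identity
then give $e^{-\gamma t}v\in L^2((0,\infty);V)$ for all $\gamma>0$. The
Laplace transforms of $v$ and $F$ satisfy \eqref{res}. By \eqref{K},
\eqref{R} and Plancherel's theorem,
\[
\|e^{-\gamma t}wv\|_{L^2_{t,x}}\le KC_*\|e^{-\gamma t}F\|_{L^2_{t,x}},
\]
and we let $\gamma\to0$.

For general $v_0$, the difference $v-e^{tA}v_0$ solves the linearized
problem with zero initial value and forcing $F+Te^{tA}v_0$. Apply the
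case just treated and Lemma \ref{Osmooth}.
\end{proof}

\begin{lemma}\label{decay}
If $v$ solves \eqref{pert} and $Tv+F\in L^2((0,\infty)\times\Omega)$,
then $\|v(t)\|\to0$.
\end{lemma}

\begin{proof}
We first show that $e^{tA}\to0$ strongly. Let $z=e^{tA}z_0$ with
$z_0\in D(A)$. Testing its equation with $z_t$ gives
$\|z_t\|^2+\frac d{dt}\|\nabla z\|^2\le\|\nabla z\|^2$. By
\eqref{Oenergy}, the nonincreasing function
$\|e^{tA}Az_0\|^2=\|z_t\|^2$ is then integrable, so it tends to zero.
The range of $A$ is dense, because $\Re(A^*z,z)=-\|\nabla z\|^2$ shows
that $A^*$ is injective. Since $e^{tA}$ is a contraction, the claim
follows.

For $t\ge t_0$, the energy identity gives
\[
\|v(t)-e^{(t-t_0)A}v(t_0)\|^2\le\int_{t_0}^\infty\|Tv+F\|^2 .
\]
Let $t\to\infty$ and then $t_0\to\infty$.
\end{proof}

\subsection{Proof of linearized stability}

\begin{proof}[Proof of Theorem \ref{theo-lin}]
\emph{Sufficiency.} Under (D), the bound \eqref{R} holds by Propositions
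\ref{res-high} and \ref{res-low}. The energy identity gives
\[
\frac d{dt}\|v\|^2+\|\nabla v\|^2\le\|Tv+F\|^2\le8\|wv\|^2+2\|F\|^2 .
\]
Together with \eqref{wake-est} this proves \eqref{linest}. Lemma
\ref{decay} gives the decay.

\medskip
\emph{Necessity.} Assume \eqref{linest}. If $v\ne0$ were an $H^1$
eigenfunction with $\Re\lambda\ge0$, then $e^{\lambda t}v$ would violate
\eqref{linest}. So let $v\in L^4$, $\nabla v\in L^2$, solve \eqref{eig}
with $\lambda=0$. By the Gagliardo--Nirenberg inequality,
$v\in L^5\cap L^6$. By Proposition \ref{decomp},
$G:=Tv\in L^2\cap L^{15/8}$.

For $0<\gamma\le1$, let $v_\gamma\in V$ be the solution, given by the
Lax--Milgram lemma, of
\[
\ell_\gamma(\varphi):=((\gamma+\partial_1)v_\gamma,\varphi)
+(\nabla v_\gamma-G,\nabla\varphi)=0\qquad\text{for all }\varphi\in V .
\]
Then $\|\nabla v_\gamma\|\le\|G\|$, and $N_\gamma(v_\gamma)$ is bounded
by \eqref{t2}. Let $v_*$ be any weak limit in $L^6$ as $\gamma\to0$. The
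difference $v-v_*$ solves the homogeneous steady Oseen system in
$\Omega$, vanishes on $\partial\Omega$, and has finite Dirichlet
integral. It tends to zero at infinity by Lemma \ref{rep}. Such a
solution is zero \cite[Chapter VII]{G1}. Hence $v_\gamma\to v$ in
$L^2_{loc}$.

We claim that $v_\gamma$ is bounded in $L^5$. For every divergence-free
$\varphi\in H^1(\RR^2)$,
\[
|\ell_\gamma(\varphi)|=|\ell_\gamma(\cC\varphi)|
\le C\|\varphi\|_{H^1(B_{2R})} .
\]
By the Hahn--Banach theorem,
$\ell_\gamma(\varphi)=(f^0,\varphi)+(f^1,\nabla\varphi)$, with $f^0,f^1$
supported in $\bar B_{2R}$ and bounded in $L^2$ uniformly in $\gamma$.
Consequently
\[
v_\gamma=(\gamma+\partial_1-\Delta)^{-1}\PP f^0+\cM_\gamma(G+f^1),
\]
and \eqref{mult} gives
$\|v_\gamma\|_{L^5}\le C(\|f^0\|_{L^{15/13}}+\|G+f^1\|_{L^{15/8}})\le C$.

Since $w\in L^{10/3}$, it follows as in \eqref{compact} that
$F_\gamma:=T(v-v_\gamma)\to0$ in $L^2$. Now $e^{\gamma t}v_\gamma$
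solves the linearized equations with forcing $e^{\gamma t}F_\gamma$.
Apply \eqref{linest} with this forcing cut off after time $t$, divide by
$\int_0^te^{2\gamma t'}dt'$, and let $t\to\infty$. We obtain
$\|\nabla v_\gamma\|^2\le C\|F_\gamma\|^2\to0$. Thus $\nabla v=0$, and
$v=0$.
\end{proof}

\section{Nonlinear stability}

In this section we assume \eqref{R}, and $v$ solves \eqref{pert} with
$F=v\otimes v$. We put $\eps:=\|v_0\|$, and we may suppose that
$\eps>0$. For a time interval $I$, write
\[
\|z\|_I^2:=\sup_I\|z\|^2+\int_I\|\nabla z\|^2 .
\]
Ladyzhenskaya's inequality gives, with an absolute constant,
\begin{equation}\label{Lady}
\|z\|_{L^4(I\times\Omega)}\le C\|z\|_I .
\end{equation}
By causality and time invariance, \eqref{linest} and \eqref{wake-est}
hold on every time interval, with the same constants.

\subsection{Auxiliary energy estimates}

\begin{proposition}\label{apriori}
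There is $C_2$, depending only on $C_1$, with the following property.
Set $C_3:=1+C_2K^2$. If
\begin{equation}\label{size}
4C_2C_3K^2\eps^2<1,
\end{equation}
then $\|v\|_{[0,\infty)}^2\le4C_3\eps^2$.
\end{proposition}

\begin{proof}
Let
\[
\mathcal E(t):=\sup_{t'\le t}\Big(\|v(t')\|^2
+\int_0^{t'}\|\nabla v\|^2\Big).
\]
This function is continuous, $\mathcal E(0)=\eps^2$, and
$\|v\|^2_{[0,t]}\le2\mathcal E(t)$. Since $(v\otimes v,\nabla v)=0$, the
energy identity gives $\mathcal E(t)\le\eps^2+4\int_0^t\|wv\|^2$. By
\eqref{Lady}, $\|v\otimes v\|_{L^2([0,t]\times\Omega)}\le C\mathcal E(t)$.
Hence \eqref{wake-est} yields
\[
\mathcal E(t)\le\eps^2+C_2K^2\big(\eps^2+\mathcal E(t)^2\big)
=C_3\eps^2+C_2K^2\mathcal E(t)^2 .
\]
Under \eqref{size}, this inequality excludes the value
$\mathcal E(t)=2C_3\eps^2$. By continuity, $\mathcal E(t)<2C_3\eps^2$
for all $t$.
\end{proof}

Fix any $\eps_0$ satisfying \eqref{size}, and let $\eps\le\eps_0$. From
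now on constants may depend on $U$ and $\eps_0$. By Proposition
\ref{apriori}, \eqref{Lady} and \eqref{wake-est},
\begin{equation}\label{global}
\|v\|_{[0,\infty)}+\|v\|_{L^4_{t,x}}
+\|Tv+v\otimes v\|_{L^2_{t,x}}\le C\eps .
\end{equation}

\begin{proposition}\label{timeder}
For $t\ge1$, we have $\int_t^\infty\|\nabla v_t\|^2\le C\eps^2/t$.
\end{proposition}

\begin{proof}
For $\delta>0$, the difference quotient
$z=\delta^{-1}(v(\cdot+\delta)-v)$ solves the linearized problem with
$F=v(\cdot+\delta)\otimes z+z\otimes v$. On an interval $I$ with left
endpoint $t_0$, \eqref{linest} and \eqref{Lady} give
\[
\|z\|_I\le C\|z(t_0)\|+C\big(\|v\|_{L^4(I\times\Omega)}
+\|v\|_{L^4((I+\delta)\times\Omega)}\big)\|z\|_I .
\]
By \eqref{global}, we can divide $[t,\infty)$ into a bounded number of
intervals on which the last term can be absorbed. Thus, uniformly in
$\delta$ and $t$,
\begin{equation}\label{mono}
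\|z\|_{[t,\infty)}\le C\|z(t)\| .
\end{equation}

Let $m(t)$ be the mean of $\|\nabla v\|+\|Tv+v\otimes v\|$ over
$[t,t+\delta]$. Then $\|m\|_{L^2(0,\infty)}\le C\eps$. Test the equation
for $v$ with the fixed function $z(t)$, and average over $[t,t+\delta]$.
This gives $\|z\|^2\le m(\|z\|+\|\nabla z\|)$, and hence
\[
\|z\|^2\le m^2+2m\|\nabla z\| .
\]
Integrate over $[t,2t]$ and use \eqref{mono} on both sides, to obtain
\begin{equation}\label{doubling}
t\|z(2t)\|^2\le C\eps^2+C\eps\|z(t)\| .
\end{equation}

Put $\rho(t)=t^{-1}+t^{-1/2}$. For $t_1<\infty$ let
\[
M:=\sup_{0<t\le t_1}\frac{\|z(t)\|}{\eps\rho(t)},
\]
which is finite. We have $t^{-1}\le\min\{\rho(t),\rho(t)^2\}$ and
$\rho(t)\le2\rho(2t)$. So \eqref{doubling} gives $M^2\le C(1+M)$, and
$M$ is bounded independently of $\delta$ and $t_1$. By \eqref{mono},
$\int_t^\infty\|\nabla z\|^2\le C\eps^2/t$ for $t\ge1$. Let
$\delta\to0$.
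\end{proof}

\subsection{Proof of nonlinear stability}

\begin{proof}[Proof of Theorem \ref{theo-nonlin}]
Condition (D) implies \eqref{R}, so the results above apply. Estimate
\eqref{global} and Lemma \ref{decay} give \eqref{nl1}. By Proposition
\ref{timeder}, $\nabla v\in H^1((1,\infty);L^2)$, and for $t\ge1$,
\[
\|\nabla v(t)\|^2\le2\int_t^\infty\|\nabla v\|\,\|\nabla v_t\|
\le C\eps^2t^{-1/2}.
\]
The remaining bound in \eqref{nl2} follows from
$\|v\|_{L^p}\le C_p\|v\|^{2/p}\|\nabla v\|^{1-2/p}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smallRe}]
By Proposition \ref{res-small}, \eqref{R} holds with $R=1$ and with
$C_*$ independent of $\Rey$. The proof of \eqref{linest} used only
\eqref{R}, so (D) follows from the necessity part of Theorem
\ref{theo-lin}. The constants $C_1,C_2,C_3$ are bounded uniformly in
$\Rey$, while $K\le C/|\log\Rey|$. Therefore $\eps_0=c|\log\Rey|$
satisfies \eqref{size} if $c$ is small.
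\end{proof}

\appendix

\section{Physical discussion in the case of a cylinder}

The remarks in this appendix are heuristic, and no proof depends on
them.

Parallel-flow analysis finds the wake of a circular cylinder to be
convectively unstable from a Reynolds number of about $5$ \cite{Mo}. This
is far below the onset of vortex shedding in Example \ref{cyl}. The local
Reynolds number of the far wake is of order $|\beta|$ at every distance.
For large drag one might therefore expect amplification to continue over
infinitely many dyadic ranges of $x_1$, and so to destroy Lyapunov
stability even when there is no unstable eigenvalue.

The proof indicates why this does not happen. A disturbance of frequency
$\tau$ is carried by the stream with wavelength $2\pi/|\tau|$. The
wavelength stays fixed, while the wake widens like $x_1^{1/2}$. The
disturbance extracts energy efficiently only while these two lengths are
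comparable, that is, for $s=\tau^2x_1$ of order one. In the limit
problem, \eqref{gronwall} bounds the total gain in energy by
\[
\sup_{s>0}\exp\big(2\beta^2s^{1/2}-2s\big)=e^{\beta^4/2},
\]
which does not depend on $\tau$. Convective instability of the far wake
may thus make the constants in Theorem \ref{theo-nonlin} poor, but it
does not change the stability threshold.

\end{document}
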